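\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cyl}{\mathcal{C}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\title{Global exact controllability \\ of the critical Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Burgers equation with the half-Laplacian on the circle can be driven from any smooth state to any real analytic state, in any time, by a force acting on an arbitrarily small arc. The reachable states are identified exactly, for every nonlinear polynomial flux. For the Burgers equation, we also prove that small analytic states cannot be brought to rest by small forces.
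\end{abstract}

\section{Introduction}

The purpose of this paper is to settle the exact controllability problem for the critical Burgers equation on $\T:=\R/2\pi\mathbb{Z}$, in which the diffusion is given by $\Lambda:=(-\partial_x^2)^{1/2}$.

Our first result reads as follows:

\begin{theorem}\label{BUR}
Let $\omega\subset\T$ be open and nonempty, and let $T>0$. Let $u_0\in C^\infty(\T)$, and let $u_1$ be real analytic on $\T$.

Then there exist $u$, $h\in C^\infty([0,T]\times\T)$, with $h$ supported in $[0,T]\times\omega$, such that
\begin{eqnarray}
&&\label{EQB} \partial_t u+u\,\partial_xu+\Lambda u=h\quad\mbox{in }[0,T]\times\T\\
\mbox{and}&& u(0)=u_0,\qquad u(T)=u_1.\nonumber
\end{eqnarray}
\end{theorem}

Here and below, states and controls are real valued. A smooth solution is determined by $u_0$ and $h$, by the $L^2$ energy estimate. The choice $u_1=0$ gives global null controllability in arbitrarily small time.

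We point out that Theorem~\ref{BUR} needs both the nonlocal term and the nonlinear one. Without $\Lambda u$, a smooth solution which vanishes at time $T$ vanishes outside $\omega$ at all times. Without $u\,\partial_xu$, one is left with the half-heat equation, which is not null controllable from a small arc in any time \cite[Theorem~4]{K17}. The statement also fails when $\Lambda$ is replaced by $-\partial_x^2$, since in that case there are large states which cannot be brought to rest in a short time \cite{GI}.
\medskip

Theorem~\ref{BUR} follows from a complete description of the reachable states of a wider class of equations. To formulate it, we take a real polynomial $f$ of degree at least~$2$ and we consider
\begin{equation}\label{EQ}
\partial_tu+\partial_x\big(f(u)\big)+\Lambda u=h.
\end{equation}
We say that $u_1$ is \emph{reachable} from $u_0$ in time $T$ if \eqref{EQ} has a solution $u\in C^\infty([0,T]\times\T)$ with $u(0)=u_0$ and $u(T)=u_1$, for some $h$ whose support is contained in $[0,T]\times\omega$.

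\begin{theorem}\label{MAIN}
Let $\omega\subsetneq\T$ be a nonempty open arc, $T>0$ and $u_0$, $u_1\in C^\infty(\T)$. Then $u_1$ is reachable from $u_0$ in time $T$ if and only if $u_1$ is real analytic in a neighborhood of $\T\setminus\omega$.
\end{theorem}

Thus the reachable set depends neither on the initial state, nor on the time, nor on the flux. It contains the value at time $T$ of every smooth unforced solution, so that \eqref{EQ} is also globally exactly controllable to trajectories. Theorem~\ref{BUR} is the case $f(u)=u^2/2$, applied to an arc contained in the control region.
\medskip

For the linear equation $\partial_tu+\Lambda^\gamma u=h$, null controllability from a small arc holds if $\gamma>1$, see \cite{MZ,Mi}, and fails if $\gamma\le1$, see \cite{K17,K20}. The states which can be brought to rest when $\gamma=1$ are studied in \cite{HK}. The unforced critical Burgers equation has global smooth solutions, analytic for positive times \cite{KNS}. As far as we know, its null controllability was open even for small states and large times.

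For the viscous Burgers equation, local exact controllability is proved in \cite{FI}, and small analytic states are joined in \cite{LR}. The global small-time results in \cite{Ch,Ma} use an additional force which acts on the whole domain. In Theorem~\ref{MAIN} there is no such force, and no restriction on the size or on the radius of analyticity of the target.
\medskip

Global controllability of a parabolic equation is usually obtained by approaching the target and then applying a local theorem. This route is closed for \eqref{EQB}, because the local theorem is false. We write $\|g\|_A:=\sum_{k}|\hat g_k|$ for $g=\sum_k\hat g_ke^{ikx}$.

\begin{theorem}\label{COST}
Let $u$ be a smooth solution of \eqref{EQB}, with $h=0$ in $[0,T]\times I$ for some nonempty open arc $I$. Suppose that $u(T)=0$, and that $u(0)$ is real analytic on $\T$ and not identically zero. Then
$$ \|u(0)\|_A+\int_0^T\|h(t)\|_A\,dt\ \ge\ \frac12.$$
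\end{theorem}

This is a nonlinear counterpart of the obstructions in \cite{K17,HK}. For instance, the state $\varepsilon\cos x$ can be brought to rest in any time, but the cost does not tend to zero with $\varepsilon$, however long we wait.
\medskip

Let us describe the plan of the paper. We extend the state to a function $v$ on the lower half-cylinder and we measure its failure to be holomorphic by $m:=\dbar v$, as in the theory of almost analytic extensions \cite{Dy}. Solutions of \eqref{EQ} then arise from an \emph{inviscid} equation in two dimensions, in which $m$ is transported by the vector field $f'(v)-i$. A large control can make this field point upwards on $\omega$, and we use it to push all of $m$ out of the half-cylinder. This last step follows Coron's return method for the Euler equations \cite{Co}, with $m$ in the role of the vorticity. For an earlier use of complex characteristics in a nonlocal transport equation, see \cite{CC}. Our argument relies on one complex variable, and does not cover the critical quasi-geostrophic equation.

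Section~\ref{SWEEP} constructs the vector fields which expel $m$, and Section~\ref{LIFT} relates the two equations. Theorem~\ref{MAIN} is then proved in two steps, first in Section~\ref{ZERO} for the target zero and suitable initial states, and then in Section~\ref{END} in general. Theorem~\ref{COST} is proved in Section~\ref{LOW}. Three auxiliary lemmas are proved in Appendices~A and~B.

\section{Sweeping compact sets out of the half-cylinder with holomorphic vector fields}\label{SWEEP}

We let $\cyl:=\C/2\pi\mathbb{Z}$, with coordinate $z=x+iy$, we identify $\T$ with $\{y=0\}$, and we set $\cyl_-:=\{y<0\}$. A complex valued function on $\cyl$ is also regarded as a planar vector field. We denote by $\alpha s^q$ the leading term of $f'(s)$, so that $\alpha\ne0$ and $q\ge1$. We fix a closed arc $J\subset\T$, with endpoints $a_1\ne a_2$, on which no control will act.

For a real $b\in C^\infty(\T)$ and $z\in\cyl_-$, we set
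$$ Sb(z):=\frac1{2\pi}\int_\T\cot\frac{z-x}{2}\,b(x)\,dx=i\hat b_0+2i\sum_{k<0}\hat b_ke^{ikz}.$$
This function is holomorphic in $\cyl_-$ and smooth up to $\T$, where
\begin{equation}\label{TRACE}
Sb=Hb+ib.
\end{equation}
Here $H$ is the Hilbert transform, with multiplier $-i\operatorname{sign}k$, so that $\Lambda=H\partial_x$.

We denote by $\mathcal H$ the space of smooth functions $g:\cyl\to\C$ which are holomorphic in $\cyl_-$, tend to zero uniformly as $y\to-\infty$, and vanish for $y\ge1$. We also consider the real vector spaces
$$ \mathcal R:=\{r\in\mathcal H:\ r\mbox{ is real on }J\}\qquad\mbox{and}\qquad \mathcal R_0:=\{r\in\mathcal R:\ r(a_1)=r(a_2)=0\}.$$
The restrictions to $\overline{\cyl_-}$ of the elements of $\mathcal H$ are exactly the functions $Sb$, with $b$ of zero mean. The elements of $\mathcal R$ correspond to those $b$ which vanish on $J$.

\begin{lemma}\label{SPAN}
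For any $z_0\in\overline{\cyl_-}\setminus J$, we have that $\{r(z_0):\ r\in\mathcal R_0\}=\C$.
\end{lemma}

\begin{proof}
If not, there is $c\in\C\setminus\{0\}$ with $\Re(c\,r(z_0))=0$ for all $r\in\mathcal R_0$. On $C_c^\infty(\T\setminus J)$, the functional $b\mapsto\Re(c\,Sb(z_0))$ then vanishes on the common kernel of the real functionals $\hat b_0$, $Sb(a_1)$ and $Sb(a_2)$. So there are $c_0$, $c_1$, $c_2\in\R$ such that
\begin{equation}\label{LAG}
\Re(c\,Sb(z_0))=c_0\hat b_0+c_1Sb(a_1)+c_2Sb(a_2)
\end{equation}
for all such $b$. Taking $b$ supported away from $z_0$, we find that
$$ \frac c2\cot\frac{z_0-x}2+\frac{\bar c}2\cot\frac{\bar z_0-x}2=c_0+c_1\cot\frac{a_1-x}2+c_2\cot\frac{a_2-x}2$$
for $x$ in an interval, and hence as meromorphic functions of $x$.

If $z_0\notin\T$, the pole at $z_0$ gives $c=0$. If $z_0\in\T\setminus J$, comparison of the poles gives $\Re c=c_1=c_2=0$, and then $c_0=0$. By \eqref{TRACE}, formula \eqref{LAG} becomes $b(z_0)\Im c=0$ for all $b$, so that $c=0$ again. In both cases we have a contradiction.
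\end{proof}

Next we show that, away from $J$, the condition of being real on $J$ costs only a small error. This is a Runge property of the type known for the fractional Laplacian \cite{DSV,GSU}, and we prove it by duality, as in \cite{GSU}.

\begin{lemma}\label{RUNGE}
Let $g\in\mathcal H$, let $K'\subset\cyl\setminus J$ be compact and let $\delta>0$. Then there exists $r\in\mathcal R$ such that $|r-g|<\delta$ on $K'$.
\end{lemma}

\begin{proof}
Let $K'':=K'\cap\overline{\cyl_-}$, and let $J'\supset J$ be an open arc whose closure does not meet $K'$. We write $g=Sb_1+Sb_2$ on $\overline{\cyl_-}$, where $b_1\in C_c^\infty(\T\setminus J)$ and $b_2\in C_c^\infty(J')$ have zero mean. This is possible because $J'\setminus J$ is open and nonempty.

Let $\mu$ be a complex measure on $K''$ such that $\Re\int Sb\,d\mu=0$ for every $b\in C_c^\infty(J'\setminus J)$ of zero mean. The function
$$ x\longmapsto\Re\int_{K''}\cot\frac{z-x}2\,d\mu(z)$$
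is constant on $J'\setminus J$ and real analytic on $J'$. Hence it is constant on $J'$, and $\Re\int Sb_2\,d\mu=0$. By the Hahn--Banach Theorem over $\R$, the function $Sb_2$ is a uniform limit on $K''$ of such functions $Sb$. Thus there is $r_1\in\mathcal R$ with $|r_1-g|<\delta$ on $K''$.

By compactness, this inequality holds on $K'\cap\{y\le\eta\}$ for some $\eta>0$. We take $r:=g+\chi(y)(r_1-g)$, where $\chi$ is smooth, has values in $[0,1]$, equals $1$ for $y\le0$ and vanishes for $y\ge\eta$.
\end{proof}

With these two results, we construct the reference flow:

\begin{lemma}\label{FLUSH}
Let $K\subset\cyl\setminus J$ be compact. Then there exists a finite sum
$$ r(\tau,z)=\sum_j\sigma_j(\tau)\,r_j(z),\qquad\mbox{with }\sigma_j\in C_c^\infty((0,1),\R)\mbox{ and }r_j\in\mathcal R,$$
such that the flow $\Phi_\tau$ of the vector field $\alpha r^q$, starting at $\tau=0$, satisfies
\begin{eqnarray}
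&&\label{AWAY}\Phi_\tau(K)\cap J=\emptyset\quad\mbox{for all }\tau\in[0,1]\\
\mbox{and}&&\label{UP}\sup_{\tau\in(0,1)}\Im\Phi_\tau(z)>0\quad\mbox{for all }z\in K.
\end{eqnarray}
\end{lemma}

\begin{proof}
For $\rho\in\mathcal R_0$, the field $\alpha\rho^q$ is smooth and bounded, hence complete. It is tangent to $J$ and vanishes at its endpoints, so its flow preserves $J$ and $\cyl\setminus J$. Let $\Gamma$ be the group generated by all these flows.

By Lemma~\ref{SPAN}, two of these fields are linearly independent at any given point of $\overline{\cyl_-}\setminus J$. By the Inverse Function Theorem, the $\Gamma$-orbit of this point contains a neighborhood of it. Since $\overline{\cyl_-}\setminus J$ is connected, it lies in a single orbit. This orbit contains a neighborhood of $\T\setminus J$, and so it meets $\{y>0\}$.

By compactness, there are $\gamma_1,\dots,\gamma_n\in\Gamma$ such that each point of $K$ is sent into $\{y>0\}$ by one of them. We perform $\gamma_1$, $\gamma_1^{-1}$, $\gamma_2$, $\gamma_2^{-1},\dots$ in succession. This amounts to following finitely many fields $\pm\alpha\rho_j^q$, for positive times $s_j$. Each of these fields can be written as $\alpha g_j^q$, where $g_j\in\mathcal H$ is either $\rho_j$ or $e^{i\pi/q}\rho_j$.

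We choose $\sigma_j\ge0$ with consecutive disjoint supports in $(0,1)$ and with $\int\sigma_j^q=s_j$, and we set $g:=\sum_j\sigma_jg_j$. The flow of $\alpha g^q$ satisfies \eqref{AWAY} and \eqref{UP}. Let $K'\subset\cyl\setminus J$ be a compact neighborhood of its trajectories issuing from $K$. By compactness and Gronwall's Lemma, both properties persist if the field is changed by a uniformly small amount on $K'$. So Lemma~\ref{RUNGE} allows us to replace each $g_j$ by some $r_j\in\mathcal R$.
\end{proof}

\section{Lifting the equation to the half-cylinder}\label{LIFT}

In order to reverse time later on, we allow both signs of the diffusion. Namely, we fix $\nu\in\{-1,1\}$ and we consider
\begin{equation}\label{EQNU}
\partial_tu+\partial_x\big(f(u)\big)+\nu\Lambda u=h.
\end{equation}
We write $\partial:=\frac12(\partial_x-i\partial_y)$ and $\dbar:=\frac12(\partial_x+i\partial_y)$. For a vector field $V$ and a complex valued function $m$, we have
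$$ \dv(Vm):=\partial_x(m\Re V)+\partial_y(m\Im V)=\partial(Vm)+\dbar(\bar Vm).$$

\begin{lemma}\label{REC}
Let $v\in C^\infty([0,T]\times\overline{\cyl_-})$, $m:=\dbar v$ and $V:=f'(v)-i\nu$. Suppose that $m$ has compact support, that $v\to0$ uniformly as $y\to-\infty$, and that
\begin{equation}\label{CONT}
\partial_tm+\dv(Vm)=0\quad\mbox{in }[0,T]\times\cyl_-.
\end{equation}
Then there exists a real function $u\in C^\infty([0,T]\times\T)$ with the following property. If $E$ is either $J$ or $\T$, and at some time $t$ we have
\begin{equation}\label{REAL}
\Im v=\Im\partial_tv=m=0\quad\mbox{on }E,
\end{equation}
then, at that time,
\begin{equation}\label{CONC}
u=v\quad\mbox{and}\quad\partial_tv+\partial_x\big(f(v)\big)+\nu\Lambda u=0\quad\mbox{on }E.
\end{equation}
\end{lemma}

\begin{proof}
We define
$$ F:=\partial_tv+\partial\big(f(v)-i\nu v\big)+\bar Vm.$$
Since $f$ is holomorphic, $\dbar(f(v)-i\nu v)=Vm$. Therefore, by \eqref{CONT},
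$$ \dbar F=\partial_tm+\partial(Vm)+\dbar(\bar Vm)=0.$$
Below the support of $m$, the function $v$ is a convergent series in $e^{ikz}$ with $k<0$, depending smoothly on $t$. Hence $F\to0$ as $y\to-\infty$. It follows that $\Im F$ has zero mean on $\T$ and, by \eqref{TRACE}, that $\Re F=H(\Im F)$ on $\T$.

We can thus define $u$ on $[0,T]\times\T$ by
$$ \nu\,\partial_xu=-\Im F\qquad\mbox{and}\qquad u(t,a_1)=\Re v(t,a_1),$$
and we obtain that $\nu\Lambda u=-\Re F$.

Under assumption \eqref{REAL}, we have $\partial v=\partial_xv$ on $E$, and so
$$ \Re F=\partial_tv+\partial_x\big(f(v)\big)\qquad\mbox{and}\qquad\Im F=-\nu\,\partial_xv\qquad\mbox{on }E.$$
The second identity says that $u-v$ is constant on the connected set $E$, which contains $a_1$. Hence $u=v$ on $E$. The first identity gives the rest of \eqref{CONC}.
\end{proof}

To solve \eqref{CONT}, we need to recover $v$ from $m$. We fix $L>1$ and a real function $\beta\in C_c^\infty(\T\setminus J)$ with $\int_\T\beta=1$. We denote by $\mathcal M$ the space of smooth functions $m:\cyl\to\C$ supported in $\{|y|\le L+1\}$, and we set
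$$ c(m):=-2\Re\int_{\cyl_-}m\,dx\,dy.$$

\begin{lemma}\label{DBAR}
There is a real linear map $B:\mathcal M\to C^\infty(\cyl)$ such that the restriction of $Bm$ to $\overline{\cyl_-}$ is the unique smooth solution $v$ of
\begin{equation}\label{BVP}
\dbar v=m\ \mbox{ in }\cyl_-,\qquad\Im v=c(m)\,\beta\ \mbox{ on }\T,\qquad v\to0\ \mbox{ as }y\to-\infty.
\end{equation}
Moreover, $\|Bm\|_{H^{k+1}(\cyl)}\le C_k\|m\|_{H^k(\cyl)}$ for every integer $k\ge0$.
\end{lemma}

Now let $r$ be as in Lemma~\ref{FLUSH}, and let $\kappa\in C_c^\infty((-L-1,L+1))$ be equal to $1$ on $[-L,L]$. For $\lambda\ge1$, we consider the equation
\begin{equation}\label{RESC}
\partial_\tau m+\dv\big(V_\lambda[m]\,m\big)=0\ \mbox{ in }\cyl,\qquad V_\lambda[m]:=\kappa(y)\,\frac{f'(\lambda r+Bm)-i\nu}{\lambda^q}.
\end{equation}
Expanding the polynomial $f'$, we see that
\begin{equation}\label{PERT}
V_\lambda[m]=\kappa\,\alpha r^q+\lambda^{-1}\kappa\,P_\lambda(r,Bm),
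\end{equation}
where $P_\lambda$ is a polynomial of degree at most $q$, whose coefficients are bounded uniformly in $\lambda\ge1$.

\begin{lemma}\label{EXIST}
There is $C_\star\ge1$ with the following property. Let $M>0$, and let $\lambda$ be large enough in terms of $M$. Then, for any $\tau_0\in[0,1)$ and any datum $m(\tau_0)\in\mathcal M$ with $\|m(\tau_0)\|_{H^2}\le M$, equation \eqref{RESC} has a smooth solution on $[\tau_0,1]$, with $m(\tau)\in\mathcal M$ and $\|m(\tau)\|_{H^2}\le C_\star M$.
\end{lemma}

The proofs of Lemmas~\ref{DBAR} and~\ref{EXIST} use standard estimates, and are given in Appendix~A.

\section{Proof of Theorem \ref{MAIN} when $u_1=0$ and $u_0$ is analytic near the uncontrolled arc}\label{ZERO}

We prove this case for both signs of the diffusion:

\begin{proposition}\label{NULL}
Let $\nu\in\{-1,1\}$ and $T>0$, and let $u_0\in C^\infty(\T)$ be real analytic in a neighborhood of $J$. Then \eqref{EQNU} has a solution $u\in C^\infty([0,T]\times\T)$, with $h=0$ on $[0,T]\times J$, such that $u(0)=u_0$ and $u(t)=0$ for $t$ close to $T$.

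If $u_0$ is real analytic on $\T$, we may also require that $h(t)=0$ for $t$ close to $0$.
\end{proposition}

\begin{proof}
First, we extend the initial state. Let $U$ be the holomorphic extension of $u_0$ to a neighborhood of $J$ in $\cyl$. Let $\phi$ be a cutoff function supported in this neighborhood and equal to $1$ near $J$, and let $\psi\in C_c^\infty(\R)$ be equal to $1$ near $0$. We set
$$ v_0:=\phi\,U+(1-\phi)\,\psi(y)\big(u_0(x)+iy\,u_0'(x)\big)\qquad\mbox{and}\qquad m_0:=\dbar v_0.$$
Then $v_0$ has compact support, and
\begin{equation}\label{INIT}
v_0=u_0\quad\mbox{and}\quad m_0=0\quad\mbox{on }\T.
\end{equation}
The support $K$ of $m_0$ does not meet $J$. If $u_0$ is analytic on $\T$, we take $\phi=1$ near $\T$, so that $K$ does not meet $\T$.

We apply Lemma~\ref{FLUSH} to this set $K$. By compactness, there are $\eta\in(0,1)$, $L>1$ and times $0<\tau_1<\dots<\tau_N<1$ such that, for any $z\in K$,
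\begin{eqnarray}
&&\label{M1}\operatorname{dist}(\Phi_\tau(z),J)\ge2\eta\quad\mbox{and}\quad|\Im\Phi_\tau(z)|\le L-1\quad\mbox{for all }\tau\in[0,1],\\
&&\label{M2}\Im\Phi_{\tau_j}(z)\ge3\eta\quad\mbox{for some }j.
\end{eqnarray}
We use this value of $L$ in Section~\ref{LIFT}. Integration of $\dbar v_0=m_0$ gives $\int_\T v_0=-2i\int_{\cyl_-}m_0$. Since $v_0$ is real on $\T$, we get $c(m_0)=0$, and then the uniqueness in Lemma~\ref{DBAR} gives
\begin{equation}\label{BV0}
Bm_0=v_0\quad\mbox{on }\overline{\cyl_-}.
\end{equation}

Now we transport $m_0$ and we erase it in the upper half-cylinder. Let $\chi(y)$ be smooth, equal to $1$ for $y\le\eta$ and to $0$ for $y\ge2\eta$. We solve \eqref{RESC} with $m(0)=m_0$, restarting at each time $\tau_j$ from
\begin{equation}\label{KILL}
m(\tau_j^+):=\chi\,m(\tau_j^-).
\end{equation}
Let $C_\chi\ge1$ be a bound for the multiplication by $\chi$ in $H^2$. Lemma~\ref{EXIST}, with $M:=(C_\star C_\chi)^N(1+\|m_0\|_{H^2})$, shows that for large $\lambda$ this procedure defines $m$ on $[0,1]$, with $\|m\|_{H^2}\le C_\star M$.

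In particular, $Bm$ is bounded independently of $\lambda$. By \eqref{PERT} and Gronwall's Lemma, the flow $\Psi_\tau$ of $V_\lambda[m]$ satisfies $|\Psi_\tau-\Phi_\tau|\le C/\lambda$ on $K$. We fix $\lambda$ so large that $C/\lambda\le\eta$ and $\lambda^{-q}<T$.

Between the times $\tau_j$, the function $m$ solves a homogeneous linear differential equation along each trajectory of $\Psi$. So, once it vanishes on a trajectory, it remains zero there. Hence $m(\tau)$ is supported in $\Psi_\tau(K)$, and \eqref{M1} gives that
\begin{equation}\label{SUPP}
m(\tau)=0\mbox{ near }J\qquad\mbox{and}\qquad\kappa=1\mbox{ on the support of }m(\tau).
\end{equation}
By \eqref{M2}, each trajectory issuing from $K$ lies in $\{y\ge2\eta\}$ at one of the times $\tau_j$. In view of \eqref{KILL}, we conclude that
\begin{equation}\label{GONE}
m(\tau)=0\quad\mbox{for }\tau>\tau_N.
\end{equation}

We claim that $m$ is smooth on $[0,1]\times\overline{\cyl_-}$. Indeed, \eqref{KILL} does not change $m$ on $\overline{\cyl_-}$. Also, by \eqref{BVP}, the restriction of $V_\lambda[m]$ to $\overline{\cyl_-}$ depends only on the restriction of $m$ to the same set. Differentiating \eqref{RESC}, we see inductively that the one-sided time derivatives of every order agree on $\overline{\cyl_-}$ at each $\tau_j$. This proves the claim.

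We extend $r$ and $m$ by zero for $\tau>1$, and we define on $[0,T]\times\overline{\cyl_-}$
$$ v(t):=\lambda\,r(\lambda^qt)+Bm(\lambda^qt).$$
Then $\dbar v(t)=m(\lambda^qt)$, and \eqref{CONT} follows from \eqref{RESC} and \eqref{SUPP}. Let $u$ be the function given by Lemma~\ref{REC}, and let $h$ be defined by \eqref{EQNU}.

At all times, $v$ is real on $J$, because $r(\tau)\in\mathcal R$ and $\beta=0$ on $J$. Together with \eqref{SUPP}, this gives \eqref{REAL} with $E=J$. So $u=v$ on $[0,T]\times J$, and \eqref{CONC} shows that $h=0$ there. For $t\ge\lambda^{-q}$ we have $v=0$, by \eqref{GONE}, and hence $u=0$ on $\T$.

It remains to check the initial state. For small $\tau$, we have $r=0$, and so $\Im v=c(m)\beta$ on $\T$. By \eqref{RESC} and the Divergence Theorem,
\begin{equation}\label{FLUX}
\frac{d}{d\tau}\,c(m)=2\Re\int_\T m\,\Im V_\lambda[m]\,dx.
\end{equation}
This vanishes at $\tau=0$, thanks to \eqref{INIT}. Since $c(m_0)=0$, condition \eqref{REAL} holds with $E=\T$ at $t=0$. Thus $u(0)=v(0)=u_0$ on $\T$, by \eqref{BV0} and \eqref{INIT}.

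Finally, if $K$ does not meet $\T$, then $m(\tau)$ vanishes near $\T$ for small $\tau$, and \eqref{FLUX} gives $c(m(\tau))=0$. Then \eqref{REAL} holds with $E=\T$ for all small $t$, and so $h(t)=0$ for these times.
\end{proof}

\section{Completion of the proof of Theorem \ref{MAIN}}\label{END}

We use the following local regularity result, proved in Appendix~B:

\begin{lemma}\label{ANAL}
Let $u\in C^\infty([0,T]\times\T)$ solve \eqref{EQ}, with $h=0$ in $[0,T]\times I$ for some open set $I\subset\T$. Then $u(T)$ is real analytic in $I$.
\end{lemma}

If $u_1$ is reachable, the support of $h$ is a compact subset of $[0,T]\times\omega$. So Lemma~\ref{ANAL} shows that $u_1$ is analytic near $\T\setminus\omega$.

Conversely, suppose that $u_1$ is analytic near $\T\setminus\omega$. We choose the closed arc $J\ne\T$ so that its interior contains $\T\setminus\omega$ and $u_1$ is analytic near $J$. The solution is built from three pieces.

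By the classical energy method, which applies because $\Lambda\ge0$ commutes with derivatives, equation \eqref{EQ} with $h=0$ and $u(0)=u_0$ has a smooth solution on some interval $[0,t_0]$, with $0<t_0<T/2$. By Lemma~\ref{ANAL}, the state $u(t_0)$ is analytic on $\T$.

On $[t_0,T/2]$, we use Proposition~\ref{NULL} with $\nu=1$ to bring $u(t_0)$ to zero, with a control which vanishes near $t_0$. The two pieces join smoothly, since the unforced equation determines all the time derivatives at $t_0$.

Lastly, we apply Proposition~\ref{NULL} on $[0,T/2]$, with flux $-f$, with $\nu=-1$ and with initial state $u_1$. Calling $\tilde u$ the resulting solution, we set $u(t):=\tilde u(T-t)$ for $t\in[T/2,T]$. This function solves \eqref{EQ} with a control which vanishes on $J$. It is zero for $t$ near $T/2$, and $u(T)=u_1$.

The function $u$ is therefore smooth on $[0,T]\times\T$, and $h$ is supported in $[0,T]\times\overline{\T\setminus J}\subset[0,T]\times\omega$. This proves Theorem~\ref{MAIN}.

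\section{Proof of Theorem \ref{COST}}\label{LOW}

Assume, for a contradiction, that
$$ \delta:=\|u(0)\|_A+\int_0^T\|h\|_A\,dt<\frac12.$$
Since $\|u\,\partial_xu\|_A\le\|u\|_A\|\Lambda u\|_A$, the equations for the Fourier coefficients give
$$ \|u(t)\|_A+\int_0^t\big(1-\|u\|_A\big)\,\|\Lambda u\|_A\,dt'\le\delta.$$
By continuity, $\|u(t)\|_A\le\delta$ for all $t$. The function $F:=-\Lambda u-i\partial_xu$ has only negative frequencies, and $\|F\|_A=\|\Lambda u\|_A$ because $u$ is real. Thus
\begin{equation}\label{UF}
\partial_tu+(u-i)\,\partial_xu=F+h\qquad\mbox{and}\qquad\int_0^T\|F\|_A\,dt\le\delta':=\frac\delta{1-\delta}<1.
\end{equation}

We now solve, backwards in time,
\begin{equation}\label{VF}
\partial_tv+(v-i)\,\partial_xv=F,\qquad v(T)=0,
\end{equation}
in the form $v=\sum_{n\ge1}v_n(t)e^{-inx}$. The equations for the coefficients are
$$ \dot v_n=nv_n+i\sum_{j+l=n}l\,v_jv_l+\hat F_{-n},\qquad v_n(T)=0,$$
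and they can be solved successively on $[0,T]$. For fixed $N$, the sums $\Sigma_p:=\sum_{n\le N}n^p|v_n|$ satisfy, almost everywhere,
\begin{eqnarray*}
&&-\dot\Sigma_0+(1-\Sigma_0)\,\Sigma_1\le\|F\|_A\\
\mbox{and}&&-\dot\Sigma_1+(1-\Sigma_0)\,\Sigma_2\le\Sigma_1^2+\|\Lambda F\|_A.
\end{eqnarray*}
The first inequality gives $\Sigma_0\le\delta'$ and $\int_0^T\Sigma_1\le\delta'/(1-\delta')$. The second one and Gronwall's Lemma then bound $\Sigma_1$ independently of $N$. Hence $v$ is a Lipschitz solution of \eqref{VF}.

By \eqref{UF} and \eqref{VF}, the difference $w:=u-v$ satisfies
$$ \partial_tw+(u-i)\,\partial_xw+(\partial_xv)\,w=0\quad\mbox{in }(0,T)\times I,\qquad w(T)=0.$$
We recall the unique continuation theorem of Carleman \cite{Ca}, in the form which follows from the similarity principle in isothermal coordinates \cite{Ve}. Let $a$ be smooth, with $\Im a\ne0$, on a connected open planar set. If $w$ is Lipschitz, satisfies $|\partial_tw+a\,\partial_xw|\le C|w|$ almost everywhere and vanishes on a nonempty open subset, then $w\equiv0$.

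We apply this after extending $w$ by zero, and $u$ as a smooth real function, to $t>T$. We obtain that $u(0)=v(0)$ on $I$.

Both $u(0)$ and $v(0)$ extend holomorphically to a strip $\{-\varepsilon<y<0\}$, continuously up to $\T$. Their difference vanishes on the boundary arc $I$, hence identically. So the real function $u(0)$ has only negative frequencies, which forces $u(0)=0$. This contradiction proves Theorem~\ref{COST}.

\appendix

\section*{Appendix A -- The $\dbar$ problem, the transport equation and proofs of Lemmas \ref{DBAR} and \ref{EXIST}}

\begin{proof}[Proof of Lemma~\ref{DBAR}]
The difference of two solutions of \eqref{BVP} has only negative frequencies and is real on $\T$. So it vanishes, which proves uniqueness.

In Fourier series with respect to $x$, the equation $\dbar v=m$ reads $\hat v_n'+n\hat v_n=-2i\hat m_n$. A solution $v^\circ$ which tends to zero as $y\to-\infty$ is given by
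$$ \hat v^\circ_n(y):=\begin{cases}\displaystyle-2i\int_{-\infty}^ye^{-n(y-s)}\,\hat m_n(s)\,ds&\mbox{if }n\ge0,\\[3mm] \displaystyle\phantom{-}2i\int_y^0e^{-n(y-s)}\,\hat m_n(s)\,ds&\mbox{if }n<0.\end{cases}$$
By Young's inequality, and by the support condition when $n=0$,
$$ (1+|n|)\,\|\hat v_n^\circ\|_{L^2(-\infty,0)}\le C\,\|\hat m_n\|_{L^2(-\infty,0)}.$$
This bounds the derivatives in $x$, and the identity $\partial_yv^\circ=i\partial_xv^\circ-2im$ bounds the other ones. Thus $\|v^\circ\|_{H^{k+1}(\cyl_-)}\le C_k\|m\|_{H^k}$.

The formula for $n=0$ gives $\int_\T\Im v^\circ=c(m)$. So $b:=c(m)\beta-\Im v^\circ|_\T$ has zero mean, and $v:=v^\circ+Sb$ solves \eqref{BVP}. By the Fourier expansion of $Sb$ and the Trace Theorem,
$$ \|Sb\|_{H^{k+1}(\cyl_-)}\le C_k\|b\|_{H^{k+1/2}(\T)}\le C_k\|m\|_{H^k}.$$
We define $Bm$ by applying to $v$ a linear extension operator which is bounded from $H^k(\cyl_-)$ to $H^k(\cyl)$ for every $k$, see \cite{Se}.
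\end{proof}

\begin{proof}[Proof of Lemma~\ref{EXIST}]
We use the usual product and commutator inequalities in Sobolev spaces, see \cite[Chapter~3]{MB}, and the embedding $H^2(\cyl)\subset L^\infty(\cyl)$. For $k\ge2$, a smooth compactly supported solution of the linear equation $\partial_\tau m+\dv(Vm)=0$ satisfies
\begin{equation}\label{EN}
\frac d{d\tau}\|m\|_{H^k}\le C_k\big(\|V\|_{H^3}\|m\|_{H^k}+\|V\|_{H^{k+1}}\|m\|_{H^2}\big).
\end{equation}
Also, by \eqref{PERT} and Lemma~\ref{DBAR},
\begin{equation}\label{VEST}
\|V_\lambda[m]\|_{H^{k+1}}\le C_k+C_k\,\lambda^{-1}\big(1+\|m\|_{H^2}\big)^{q-1}\big(1+\|m\|_{H^k}\big).
\end{equation}
We set $C_\star:=\exp\big(2C_2(C_2+1)\big)$. We take $\lambda$ so large that $\|V_\lambda[m]\|_{H^3}\le C_2+1$ whenever $\|m\|_{H^2}\le C_\star M$.

Let $m^0$ be constant in time and equal to the datum. Let $m^{n+1}$ solve the linear equation with $V=V_\lambda[m^n]$ and with the same datum. These functions are smooth, and they take values in $\mathcal M$ because of the factor $\kappa$. By \eqref{EN} and induction, $\|m^n\|_{H^2}\le C_\star M$ on $[\tau_0,1]$.

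For fixed $k$, the quantities $Y_n:=1+\|m^n\|_{H^k}$ then satisfy $\dot Y_{n+1}\le C(Y_{n+1}+Y_n)$, by \eqref{EN} and \eqref{VEST}. Hence $Y_n(\tau)\le Y_0\,e^{2C(\tau-\tau_0)}$ for all $n$.

Finally, Lemma~\ref{DBAR} and these bounds give
$$ \|V_\lambda[m^n]-V_\lambda[m^{n-1}]\|_{H^1}\le C\|m^n-m^{n-1}\|_{L^2}.$$
So the $L^2$ energy estimate for $D_n:=\|m^{n+1}-m^n\|_{L^2}$ yields $D_n(\tau)\le C\int_{\tau_0}^\tau D_{n-1}$, and therefore $D_n\le C^{n+1}/n!$. By interpolation, $m^n$ converges in $C([\tau_0,1],H^k)$ for every $k$. The limit solves \eqref{RESC}, and the equation shows that it is smooth in time as well.
\end{proof}

\section*{Appendix B -- Analyticity away from the control}

For the unforced Burgers equation, analyticity is proved in \cite{KNS}. Since we need a local statement and a general flux, we give an argument by complex characteristics, in the spirit of \cite{Le}.

\begin{proof}[Proof of Lemma~\ref{ANAL}]
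Let $F:=-S(\partial_xu)$. This function is smooth on $[0,T]\times\overline{\cyl_-}$ and holomorphic in $z\in\cyl_-$. By \eqref{TRACE} and \eqref{EQ},
\begin{equation}\label{LOC}
\partial_tu+\big(f'(u)-i\big)\,\partial_xu=F\quad\mbox{on }[0,T]\times I.
\end{equation}
We extend $u$ (as a real function) and $F$ smoothly to $t>T$, and we extend $F$ smoothly to $y>0$. Let $x_0\in I$. For $(s,x)$ close to $(T,x_0)$, we let $(Z,W)(t;s,x)$ solve
$$ \dot Z=f'(W)-i,\qquad\dot W=F(t,Z),\qquad(Z,W)\big|_{t=s}=\big(x,u(s,x)\big).$$
For $t$ near $T$, the quantity $\Im\dot Z$ is close to $-1$. So $\Im Z$ has the sign of $s-t$.

At $t=s\le T$, we have $\partial_x(Z,W)=(1,\partial_xu)$ and $\partial_s(Z,W)=(i-f'(u),\,\partial_tu-F)$. Hence, by \eqref{LOC},
\begin{equation}\label{PROP}
\partial_s(Z,W)=\big(i-f'(u(s,x))\big)\,\partial_x(Z,W)
\end{equation}
at $t=s$. For $s<t\le T$, the point $Z$ lies in $\cyl_-$, where the linearized system is complex linear. Therefore \eqref{PROP} holds at $t=T$ too.

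The factor in \eqref{PROP} is not real. So $(s,x)\mapsto Z(T;s,x)$ is a diffeomorphism near $(T,x_0)$, and it maps the side $\{s<T\}$ onto a one-sided neighborhood of $x_0$ in $\cyl_-$. We define $G$ by $G(Z(T;s,x)):=W(T;s,x)$. By \eqref{PROP}, the differential of $G$ is complex linear in this one-sided neighborhood. Thus $G$ is holomorphic there, and it is continuous up to $\T$, where it equals the real function $u(T)$. By the Schwarz Reflection Principle, $u(T)$ is analytic near $x_0$.
\end{proof}

\end{document}
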